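\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,algorithm}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cube}[1]{\{0,1\}^{#1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\hinf}{H_\infty}
\newcommand{\ac}{\mathrm{AC}^0}
\newcommand{\nc}{\mathrm{NC}^0}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\Disp}{\mathrm{Disp}}
\newcommand{\SExt}{\mathrm{SExt}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Res}{\mathrm{Res}}
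\newcommand{\Samp}{\mathrm{Samp}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\acb}{\mathrm{AffCB}}

\title{Dispersers for Circuit Sources of Polylogarithmic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\ac$ source is the $n$-bit output of a polynomial-size, constant-depth circuit on a hidden uniform input. The best explicit extractors and dispersers for these sources need min-entropy about $n^{1/3}$, and this is so even when each output reads only three input bits. We construct an explicit disperser for $\ac$ sources of min-entropy $k=\mathrm{polylog}(n)$. It outputs $k^{\Omega(1)}$ bits and attains every value. For maps of locality $d$, and for decision forests of depth $d$, it is enough that the image has size $2^{\poly(d,\log n)}$, which is optimal up to the polynomial. We also convert all these sources deterministically into somewhere random sources with $\lceil\log n\rceil$ blocks. This gives an extractor for polylogarithmic min-entropy whose seed has only $O(\log\log n)$ bits. Removing that seed remains open.
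\end{abstract}

\section{Introduction}

Physical sources of randomness are biased and correlated, and no single function can turn every such source into a fair coin. One response is to assume that nature is computationally limited, so that the source is produced by a simple algorithm. The goal is then one deterministic function that works for all sources of this kind.

\begin{definition}[Extractor and Disperser]
Let $\mathcal X$ be a class of distributions on $\cube n$. A function $f:\cube n\to\cube m$ is an \emph{extractor} for $\mathcal X$ with error $\epsilon$ if $f(X)$ is within statistical distance $\epsilon$ of uniform for every $X\in\mathcal X$. It is a \emph{(zero-error) disperser} for $\mathcal X$ if $\supp(f(X))=\cube m$ for every $X\in\mathcal X$. It is \emph{explicit} if it is computable in deterministic polynomial time.
\end{definition}

\begin{definition}[Min-Entropy]
We write $\hinf(X)\ge k$ if $\Pr[X=x]\le2^{-k}$ for every $x$.
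\end{definition}

Trevisan and Vadhan \cite{TV00} proposed studying sources sampled by polynomial-size circuits. Under hardness assumptions, extractors for these sources now reach polylogarithmic entropy (see \cite{BCG+26} and the references there). Unconditional results require weaker samplers, and they have remained far from this range.

\paragraph*{Constant-Depth Sources}
De and Watson \cite{DW12} and Viola \cite{Vio14} gave the first extractors for \emph{$d$-local} sources, in which each output depends on $d$ uniform input bits. Viola also handled $\ac$ sources, with entropy about $n^{2/3}$, by a reduction to affine sources. Li's affine extractor \cite{Li16} lowered this to about $\sqrt n$, which is the limit of such reductions \cite{ACG+22}. Chandrasekaran, Goodman and Zuckerman \cite{CGZ26} recently passed this barrier. Their extractor for quadratic sources handles $2$-local sources of polylogarithmic entropy. By a reduction, it handles $\nc$ and $\ac$ sources of entropy $n^{1/3+\alpha}$. We know of no better bound in the literature, even for dispersers with one output bit and locality $3$.

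Our main result is a disperser for $\ac$ sources of polylogarithmic entropy. Throughout, $n\ge4$, $k\le n$, and circuits have size at least $n$.

\begin{theorem}[Dispersers for $\ac$ sources, see Section~\ref{sec:apps}]\label{thm:ac0}
There is a constant $C$ such that for all $n,k$ there is an explicit $\Disp:\cube n\to\cube m$, with $m=k^{\Omega(1)}$, that has the following property. If $X$ is sampled by a circuit of size $S$ and depth $D$, and $\hinf(X)\ge k\ge(\log S)^{CD}$, then
\[
\supp(\Disp(X))=\cube m .
\]
\end{theorem}

Replacing the exponent $CD$ by $o(D)$ would improve the known lower bounds for constant-depth circuits. Indeed, if a Boolean function has a small circuit, then rejection sampling gives a slightly deeper circuit that samples a source of min-entropy $n-2$ on which the function is constant.

\paragraph*{Local Sources and Decision Forests}
A \emph{decision forest} of depth $d$ is a map $P:\cube s\to\cube n$ in which each output is computed by a decision tree of depth $d$. Every $d$-local map is such a forest. For forests we need no assumption on the output distribution beyond the size of its support.

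\begin{theorem}[Dispersers for decision forests, see Section~\ref{sec:apps}]\label{thm:forest}
Let $C$ and $\Disp$ be as in Theorem~\ref{thm:ac0}. If $P$ is a decision forest of depth $d\ge1$ whose image has at least $2^k$ elements, and $k\ge(d\log n)^C$, then $\Disp$ maps the image of $P$ onto $\cube m$.
\end{theorem}

The dependence on $d$ is polynomial, so $d$ may be as large as $n^{\Omega(1)}$. A bound of this form is the best possible. Any $2^d$ strings form the image of a $d$-local map, and the usual cube lemma shows that $k=\Omega(\log n)$ is needed already for $d=1$.

\paragraph*{Extraction with a Tiny Seed}
A distribution on $J$ blocks is \emph{somewhere random} if it is a convex combination of distributions in each of which some block is uniform.

\begin{theorem}[Somewhere extractors, see Section~\ref{sec:apps}]\label{thm:somewhere}
For all $n,k$ there are explicit functions $\SExt$ and $\Ext$ with the following properties. Let $X$ have min-entropy at least $k$. Suppose it is sampled by a circuit with $k\ge(\log S)^{CD}$, or by a forest with $k\ge(d\log n)^C$. Then:
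\begin{enumerate}
\item $\SExt(X)$ is $k^{-\Omega(1)}$-close to a somewhere random source with $\lceil\log n\rceil$ blocks of $k^{\Omega(1)}$ bits.
\item $\Ext(X,Y)$ has $k^{\Omega(1)}$ bits and is $k^{-\Omega(1)}$-close to uniform, where $Y$ is an independent uniform seed of $O(\log k)$ bits.
\end{enumerate}
\end{theorem}

For $k=\mathrm{polylog}(n)$ the seed has $O(\log\log n)$ bits. General sources of this entropy need a seed of $\Omega(\log n)$ bits \cite{NZ96}.

We do not obtain a \emph{seedless extractor} at this entropy, and our results do not cover general quadratic sources. In these two respects they do not subsume \cite{CGZ26}. Section~\ref{sec:open} describes the remaining obstacle.

\paragraph*{AI Disclosure}
This paper, including its proofs, was produced by an AI model.

\section{Notation}
Logarithms are base $2$. We identify $\{0,1\}$ with $\F_2$, and degree means degree over $\F_2$ unless we say otherwise. We write $U$ for a uniform string whose length is clear from the context. The collision probability of $X$ is $\cp(X)=\sum_x\Pr[X=x]^2\le2^{-\hinf(X)}$.

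A \emph{restriction} $\rho$ fixes some input variables and leaves the others free. We write $P|_\rho$ for the resulting map on the free variables. A \emph{$\theta$-random restriction} is specified by a pair $(x,I)$. The set $I$ of free variables contains each variable independently with probability $\theta$, and the other variables are fixed according to a uniform string $x$.

The constructions depend on one integer parameter $\lambda$. We always assume
\[
\max(C_0,\log n)\le\lambda\le n
\]
for a sufficiently large constant $C_0$. The exponent in $\poly(\lambda)$ is an absolute constant. We put $J=\lceil\log n\rceil$ and $H=2^J$. Nothing depends on the number $s$ of inputs of the sampler.

\section{Proof Overview}

\subsection{A First Attempt: Reducing the Locality}
By the switching lemma, it suffices to handle forests of depth $O(\log n)$. Earlier work goes on to fix inputs until the whole source has locality $1$ \cite{Vio14} or $2$ \cite{CGZ26}. This costs a power of $n$ in entropy, and the cost is unavoidable. Consider the source that lists all monomials of degree at most $d$ in $\mathrm{polylog}(n)$ variables, where $d\approx\log n/\log\log n$. Every restriction with at least $d$ free variables still has degree $d$.

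One could instead regard the forest as a polynomial source. However, the tools of \cite{CGZ26}, namely the Cauchy--Schwarz inequality and the Cohen--Tal theorem \cite{CT15}, lose exponentially in the degree.

\subsection{A Structure Theorem for Forests}
In the example above, a random restriction does not remove the outputs of high degree, but it does make them rare \emph{among the nonconstant outputs}. We show that this happens for every forest. After a suitable restriction, almost all nonconstant outputs are single variables or their negations, and no variable accounts for many of them. The cost in entropy is only $\poly(d,\log n)$.

The number of nonconstant outputs can be any number from polylogarithmic to $n$, and it varies from one restriction to another. Comparing expected counts is therefore not enough. We use an encoding argument in the style of Razborov's proof of the switching lemma \cite{Raz95}.

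\subsection{Warmup: Extracting at a Known Density}
Suppose that we know roughly how many outputs are nonconstant. Hash the coordinates into buckets that hold a few nonconstant outputs each, and take the parities of a few buckets. We call the result a \emph{row}. For most pairwise independent hash functions, the row sees only distinct variables. It is then an \emph{affine} function of the hidden input, and it is exactly uniform.

Since good rows are affine, the framework of Chattopadhyay and Zuckerman \cite{CZ19} applies as it does in Li's affine extractor \cite{Li16}. An affine correlation breaker makes the good rows $t$-wise independent, and a resilient function removes the influence of the bad rows. Running this for each of the $J$ possible densities gives Theorem~\ref{thm:somewhere}.

\subsection{Finding the Right Density}
A single sample does not reveal which coordinates are constant. Arrange the candidate densities into \emph{levels}. At the right level, most rows are affine and uniform. At sparser levels, most rows are constant. At denser levels, we know only that the rows are polynomials of degree $d$. One could XOR the levels together, making each level hard for all the denser ones, but the degree would then grow exponentially with the number of levels.

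We instead use a version of the challenge-response method \cite{BKS+10,BRSW12,Sha11}, which also appears in \cite[Appendix A]{CGZ26}. Every level issues a challenge to all sparser levels, and the output is taken from the sparsest level that answers all of its challenges. Challenges have low degree, while responses are majorities of long blocks. So there are only two scales of complexity, whatever the number of levels.

A level that is too sparse gives almost fixed responses, so it fails the random challenge of the right level. The right level faces arbitrary challenges, but fixing them only confines the input to a set of low degree. On such a set, long majorities can still take any prescribed values. Hence, with positive probability, the right level answers correctly and outputs any string we choose.

\subsection{The Disperser}
Two difficulties remain. First, only \emph{most} rows behave as described, so we need randomness to choose rows. We feed the somewhere random source into a sampler and obtain a short list of hash functions, most of which are good at every level simultaneously. Second, two good rows in the list may use the same variables. So each row is made very long, and a correlation breaker applied to its prefix points to a small block inside it. The selected blocks are then mostly linearly independent. This step fails so rarely that we can take a union bound over all values of the somewhere random source.

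\section{Preliminaries}

\subsection{Definitions}
An output of a forest $P$ is \emph{live} if it is a nonconstant function. We let $n_P$ be the number of live outputs. An output is a \emph{literal on $u_j$} if, as a function, it equals $u_j$ or $u_j+1$.

\begin{definition}[$\delta$-Literal Forest]
A forest $P$ is \emph{$\delta$-literal} if $n_P>0$ and two independent, uniformly random live outputs are literals on distinct variables with probability at least $1-\delta$.
\end{definition}

If $P$ is $\delta$-literal, then $n_P\ge1/\delta$, and at most $\delta n_P$ live outputs are not literals. Also $\sum_jm_j^2\le\delta n_P^2$, where $m_j$ counts the outputs that are literals on $u_j$.

\subsection{Results from Prior Work}
We use an affine correlation breaker that allows the source to be tampered with. We state it with crude parameters.

\begin{theorem}[\cite{CL22,Li23}; see {\cite[Section 2.9]{LZ24}}]\label{thm:acb}
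For all $n_0,t,m,a\ge1$ and $\epsilon\in(0,1/2)$ there are $d_0,k_0\le\poly(t,m,a,\log(n_0/\epsilon))$ and an explicit $\acb:\F_2^{n_0}\times\F_2^{d_0}\times\cube a\to\cube m$ with the following property. For $0\le i\le t$, let $X^i=A^i+B^i$, let $Y^i$ be a seed and let $\alpha^i$ be a fixed string. Suppose that
\begin{enumerate}
\item $(A^i)_i$ is independent of $(B^i,Y^i)_i$,
\item $\hinf(A^0)\ge k_0$ and $Y^0$ is uniform, and
\item $\alpha^0\ne\alpha^i$ for all $i\ge1$.
\end{enumerate}
Then $\acb(X^0,Y^0,\alpha^0)$ is $\epsilon$-close to uniform given $(\acb(X^i,Y^i,\alpha^i))_{i\ge1}$.
\end{theorem}

\begin{theorem}[\cite{Mek17}]\label{thm:meka}
For every large $N_0$ there are $N\in[N_0,N_0^{O(1)}]$ and an explicit monotone function $\Res:\cube N\to\{0,1\}$, with a depth-$3$ circuit of size $N^{O(1)}$, such that:
\begin{enumerate}
\item $\Pr[\Res(U)=1]\in[0.4,0.6]$.
\item For every set of $q$ inputs, a uniform assignment to the other inputs determines $\Res$ except with probability $O(q\log^2N/N)$.
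\end{enumerate}
\end{theorem}

\begin{fact}[\cite{AGM03}]\label{fact:agm}
If every $t$ coordinates of a distribution on $\cube N$ are $\epsilon$-close to uniform, then the distribution is $4N^t\epsilon$-close to a $t$-wise independent one.
\end{fact}

\begin{fact}[\cite{Bra10,Raz87}]\label{fact:ac0}
Let $f$ have a circuit of size $S$ and constant depth, and let $\epsilon\in(0,1/2)$.
\begin{enumerate}
\item For some $t=(\log(S/\epsilon))^{O(1)}$, every $t$-wise independent distribution fools $f$ with error $\epsilon$.
\item Under any input distribution, some polynomial of degree $(\log(S/\epsilon))^{O(1)}$ agrees with $f$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{GUV09,Zuc97}]\label{fact:guv}
For all $a\ge h\ge1$ and $\epsilon>0$ there is an explicit seeded extractor for $a$-bit sources of min-entropy $h$, with error $\epsilon$, seed length $O(\log(a/\epsilon))$ and output length $\lfloor h/2\rfloor$. For any set $B$ of outputs, of density $\beta$, fewer than $2^h$ inputs are mapped into $B$ by more than a $\beta+\epsilon$ fraction of the seeds.
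\end{fact}

\begin{fact}[\cite{Has86}]\label{fact:switch}
There is a constant $c_0\ge1$ with the following property. Under a $(c_0\log S)^{-D}$-random restriction, a multi-output circuit of size $S$ and depth $D$ becomes a forest of depth at most $c_0\log S$ with probability at least $1-1/S$.
\end{fact}

\begin{fact}[\cite{Hua19}]\label{fact:huang}
A Boolean function of sensitivity $r$ has real degree at most $r^2$.
\end{fact}

\subsection{Additional Lemmas}
Random restrictions preserve entropy. This use of hypercontractivity goes back to \cite{LV12,Vio14}.

\begin{lemma}\label{lem:entropy}
Let $P$ be any map with $\cp(P(U))\le2^{-k}$, and let $\rho$ be a $\theta$-random restriction. Then $\E_\rho[\cp(P|_\rho(U))]\le2^{-\theta k/2}$.
\end{lemma}
\begin{proof}
The expectation equals $\Pr[P(x)=P(y)]$, where $x,y$ are uniform and $(1-\theta)$-correlated. Let $\mu_z$ be the density of $P^{-1}(z)$. Small-set expansion \cite[Chapter 9]{OD14} gives $\Pr[P(x)=P(y)=z]\le\mu_z^{2/(2-\theta)}\le\mu_z^{1+\theta/2}$. By Jensen's inequality, $\sum_z\mu_z\cdot\mu_z^{\theta/2}\le(\sum_z\mu_z^2)^{\theta/2}$.
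\end{proof}

When its input is affine and uniform, a correlation breaker needs no separate seed.

\begin{lemma}\label{lem:br}
For all $t,m,a\ge1$ and $\epsilon\in(0,1/2)$ there are $w\le\poly(t,m,a,\log(1/\epsilon))$ and an explicit $\Br:\F_2^w\times\cube a\to\cube m$ with the following property. Let $W^1,\dots,W^r:\F_2^s\to\F_2^w$ be surjective affine maps, where $r\le t$, and let $\alpha^1,\dots,\alpha^r$ be distinct. Then $(\Br(W^i(U),\alpha^i))_{i\le r}$ is $\epsilon$-close to uniform.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:acb} with error $\epsilon/t$. Choose $n_0\ge k_0+td_0$. This is possible with $n_0$ polynomial in the other parameters, since $d_0$ and $k_0$ grow only polylogarithmically with $n_0$. Put $w=n_0+d_0$ and $\Br((x,y),\alpha)=\acb(x,y,\alpha)$.

Write $W^i=(X^i,Y^i)$. Let $\mathcal K$ be the common kernel of the linear parts of the $Y^i$, so that $\mathcal K$ has codimension at most $td_0$. Write $U=U'+U''$, where $U''$ is uniform on $\mathcal K$ and $U'$ is independently uniform on a complement. Let $A^i$ be the linear part of $X^i$ applied to $U''$, and let $B^i=X^i(U')$. The $B^i$ and $Y^i$ depend only on $U'$. Each $Y^i$ is uniform, and each $A^i$ has min-entropy at least $n_0-td_0\ge k_0$. Hence each output is $(\epsilon/t)$-close to uniform given all the others. A hybrid argument completes the proof.
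\end{proof}

\section{Structure Theorem}

\subsection{Decomposing a Forest}

\begin{theorem}\label{thm:structure}
There is a constant $c$ such that the following holds for all $d\ge1$ and $\delta\in(0,1)$. Let $P$ be a forest of depth $d$ with $n$ outputs. Suppose $\cp(P(U))\le2^{-k}$ for some $k\ge c\,d\log^2n/\delta^5$. Then $P(U)$ is a convex combination of sources $P|_\rho(U)$, and the restrictions for which $P|_\rho$ is $\delta$-literal have total weight at least $1-\delta$.
\end{theorem}

\begin{proof}
Put $K=\lceil4(1+\ln n)/\delta^2\rceil$ and $\theta=\delta/(16Kd)$. For $c$ large enough we have $\theta k\ge6K$.

\paragraph{The process.}
Let $\rho_0$ be a $\theta$-random restriction, specified by $(x,I)$. Let $\omega$ be an infinite sequence of independent uniform elements of $[n]$. We scan the outputs in the order given by $\omega$. An output that is live under the current restriction is a \emph{hit}. If a hit is a literal on $u_j$, we fix $u_j=x_j$ and continue scanning. If a hit is not a literal, the process \emph{fails}. If no live output remains, the process \emph{stalls}.

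Let $\rho_l$ be the restriction after $l$ literal hits. Let $\mathcal A_l$ be the event that $\rho_l$ is reached and has a live output. Choose $l$ uniformly from $\{0,\dots,K-1\}$, and let $\rho$ be $\rho_l$, or the last restriction reached if the process ends earlier.

For fixed $I$, $\omega$ and $l$, the process is a decision tree that queries $x$, and $\rho$ is its leaf. So $x$ is uniform on the subcube of $\rho$, and $P(U)$ is the corresponding mixture of the sources $P|_\rho(U)$.

\begin{claim}\label{claim:encode}
For every fixed $\omega$ and $l$, the process fails at hit number $l+1$ with probability at most $4d\theta$ over $(x,I)$.
\end{claim}
\begin{proof}
Suppose the process on $(x,I)$ fails at hit $l+1$, and let that hit be output $i$. Follow the tree of output $i$ along the variables fixed by $\rho_l$ until it queries a free variable $u_j$. The restricted output is neither a constant nor a literal, so it stays live after setting $u_j=b$ for some bit $b$. Map $(x,I)$ to $(x',I\setminus\{j\})$, where $x'$ is $x$ with its $j$th bit set to $b$.

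Run the process on this image. We claim that, up to the position of hit $l+1$, its restriction is always that of the original run with $u_j=b$ added. Indeed, an output that was not live is still not live. Each of the first $l$ hits was a literal on a variable other than $u_j$, because $u_j$ is free in $\rho_l$. So it is still the same literal, and its variable receives the same value. Output $i$ is then live when it is reached. Thus $i$ is also hit number $l+1$ of the new run.

The image therefore determines $i$. The variable $u_j$ is one of the at most $d$ variables that tree $i$ queries on $x'$, and $x_j$ has two possible values. So each image has at most $2d$ preimages. Each preimage is $\theta/(1-\theta)\le2\theta$ times as likely as its image.
\end{proof}

\paragraph{The process rarely ends early.}
If the process stalls after at most $K$ hits, then $P|_{\rho_0}$ is constant on a $2^{-K}$ fraction of its inputs. In that case $\cp(P|_{\rho_0}(U))\ge4^{-K}$. By Lemma~\ref{lem:entropy} and Markov's inequality, this has probability at most $4^K2^{-\theta k/2}\le2^{-K}$. Together with Claim~\ref{claim:encode}, for each $l<K$ we get
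\begin{equation}\label{eq:alive}
\Pr[\neg\mathcal A_l]\le4Kd\theta+2^{-K}\le\delta/2 .
\end{equation}

\paragraph{The final restriction is literal.}
On $\mathcal A_l$, let $n_l$ be the number of live outputs under $\rho_l$. Let $\alpha_l$ be the fraction of them that are not literals. Let $\beta_l=\sum_j(m_j/n_l)^2$, where $m_j$ counts the literals on $u_j$. Set $\alpha_l=\beta_l=0$ outside $\mathcal A_l$. If $\mathcal A_l$ holds and $2\alpha_l+\beta_l\le\delta$, then $P|_{\rho_l}$ is $\delta$-literal.

Condition on $(x,I)$ and on the scanned part of $\omega$. On $\mathcal A_l$, the next hit is then a uniformly random live output. Hence $\E[\alpha_l]\le4d\theta$ by Claim~\ref{claim:encode}.

A hit that is a literal on $u_j$ makes at least $m_j$ live outputs constant. So the expected fraction of live outputs removed by the next hit is at least $\beta_l$. Along any run, the removed fractions sum to at most $1+\frac12+\dots+\frac1n\le1+\ln n$. Hence $\sum_{l<K}\E[\beta_l]\le1+\ln n$.

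For the random choice of $l$, Markov's inequality now gives
\[
\Pr[2\alpha_l+\beta_l>\delta]\le\frac{8d\theta}{\delta}+\frac{1+\ln n}{K\delta}\le\frac\delta2 .
\]
Combining this with \eqref{eq:alive} proves the theorem.
\end{proof}

\subsection{Adjusting the Number of Live Outputs}

\begin{lemma}\label{lem:tune}
Let $P$ be $\delta$-literal. Let $0<\nu\le n_P/2$ satisfy $\delta(n_P/\nu)^2\le1/4$. Then some restriction of $P$ has between $\nu$ and $2\nu$ live outputs and is $3\delta(n_P/\nu)^2$-literal.
\end{lemma}
\begin{proof}
Each variable carries at most $\sqrt\delta\,n_P\le\nu/2$ literals. At most $\delta n_P\le\nu/2$ live outputs are not literals, so at least $\nu$ outputs are literals. Choose variables one at a time until together they carry at least $\nu$ literals. They then carry at most $3\nu/2$. Fix all other variables to $0$.

The live outputs that remain are these literals and at most $\delta n_P$ others. Two random live outputs fail to be literals on distinct variables with probability at most $2\delta n_P/\nu+\delta n_P^2/\nu^2$.
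\end{proof}

\section{Exploiting Literal Outputs}

\subsection{Affine Rows}
Let $\mathcal G$ be the family of the $H^2$ affine functions on $\F_H$. We view its members as pairwise independent hash functions $g:[n]\to\{0,\dots,H-1\}$, each described by $2J$ bits. For a power of two $M\le H$, define $\Row^{M,R}(x,g)\in\F_2^R$ by
\[
\Row^{M,R}(x,g)_r=\sum_{i\,:\,g(i)\bmod M=r}x_i,\qquad r=0,\dots,R-1 .
\]

\begin{lemma}\label{lem:rows}
Let $P$ be $\delta$-literal and put $F=n_P/M$. For uniform $g\in\mathcal G$, the map $u\mapsto\Row^{M,R}(P(u),g)$ is
\begin{enumerate}
\item constant, except with probability at most $RF$;
\item affine and surjective, except with probability at most $R/F+2\delta(RF)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an output \emph{selected} if it appears in one of the $R$ sums. The expected number of selected live outputs is at most $RF$, which proves the first item.

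For the second item we may assume that the bound is below $1$. Then $F>R$ and $M\ge1/(\delta F)\ge R$. The number of live outputs in a given sum has mean $F$ and variance at most $F$. So some sum has no live output with probability at most $R/F$. The expected number of selected live outputs that are not literals is at most $\delta RF\le\delta(RF)^2$. The expected number of pairs of selected literals on a common variable is at most $\delta n_P^2(R/M)^2=\delta(RF)^2$.

If none of these three events occurs, then each bit of the row is a constant plus a nonempty sum of variables, and different bits use disjoint sets of variables.
\end{proof}

\subsection{The Somewhere Extractor}

\begin{algorithm}[ht]
\caption{Somewhere Extractor ($\SExt$)}\label{alg:sext}
\textbf{Input:} $x\in\cube n$.\qquad\textbf{Output:} $J$ blocks of $20\lambda$ bits.

\smallskip
\textbf{Sub-Routines and Parameters:}
Let $m'=20\lambda^2$. Let $\Res$ be the function of Theorem~\ref{thm:meka} on $N$ inputs, where $H^2\le N\le n^{O(1)}$. Let $g_1,\dots,g_N$ run cyclically through $\mathcal G$. Let $t=\lambda^{c_1}$ for a large constant $c_1$. Let $\Br_0$ be the function of Lemma~\ref{lem:br} for this $t$, with advice in $[N]$, output length $m'$ and error $2^{-m'}(Nm')^{-t}$. Its input length is $w_0\le\poly(\lambda)$.

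\smallskip
For each $j\in[J]$:
\begin{enumerate}
\item Form the $N\times m'$ matrix whose $i$th row is $\Br_0(\Row^{2^j,w_0}(x,g_i),i)$.
\item Apply $\Res$ to each column.
\item Split the $m'$ resulting bits into $20\lambda$ groups of $\lambda$. The block $\SExt_j(x)$ lists the parities of the groups.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:sext}
The function $\SExt$ of Algorithm~\ref{alg:sext} is explicit. There are $\delta_0=1/\poly(\lambda)$, with $\delta_0\le1/\lambda$, and a constant $c_2$ such that the following hold.
\begin{enumerate}
\item If $P$ is $\delta_0$-literal, then $\SExt_j(P(U))$ is $(1/\lambda)$-close to uniform for some $j\in[J]$.
\item If $P$ has depth at most $\lambda$ and $\zeta\in(0,1)$, then some polynomial map $\tilde\sigma$ of degree at most $(\lambda+\log(1/\zeta))^{c_2}$ satisfies $\Pr_u[\tilde\sigma(u)\ne\SExt(P(u))]\le\zeta$.
\end{enumerate}
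\end{theorem}
\begin{proof}
Explicitness is clear. Put $\eta=\lambda^{-6}$ and $\delta_0=\eta^3/(64w_0^4)$.

\paragraph{Most rows are affine.}
Since $1/\delta_0\le n_P\le n$, some $j\in[J]$ has $2w_0/\eta\le n_P/2^j<4w_0/\eta$. Call $i\in[N]$ good if $u\mapsto\Row^{2^j,w_0}(P(u),g_i)$ is affine and surjective. By Lemma~\ref{lem:rows}, this fails for at most an $\eta$ fraction of $\mathcal G$. So at most $2\eta N$ indices are bad.

Let $B$ be the submatrix formed by the good rows. By Lemma~\ref{lem:br} and Fact~\ref{fact:agm}, the entries of $B$ are $O(2^{-m'})$-close to $t$-wise independent.

\paragraph{Bad rows have little influence.}
Let $V\in\cube{m'}$ be the result of Step~2. Let $V^0$ and $V^1$ be the results when all bad rows are replaced by zeros and by ones, respectively. By monotonicity, $V^0\le V\le V^1$ in every coordinate.

Each of the $2^{2m'}$ values of $(V^0,V^1)$ is recognized by a circuit in $B$ of constant depth and size $n^{O(1)}$. Apply Fact~\ref{fact:ac0} with error $2^{-3m'}$. For $c_1$ large enough, the distribution of $(V^0,V^1)$ is within $O(2^{-m'})$ of what it would be for uniform $B$.

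For uniform $B$, Theorem~\ref{thm:meka} gives
\[
\Pr[V^0\ne V^1]=O(m'\eta\log^2N)=O(\lambda^{-2}).
\]
When $V^0=V^1$, both agree with the result of filling the bad rows uniformly at random. Hence $V$ is $O(\lambda^{-2})$-close to $m'$ independent copies of $\Res(U)$. A parity of $\lambda$ such copies has bias at most $5^{-\lambda}$. This proves the first item.

\paragraph{Degree.}
For every $j$, each matrix entry is a function of $w_0$ parities of $x=P(u)$. So it has degree at most $w_0\lambda$ in $u$. Using Fact~\ref{fact:ac0}, replace each of the $Jm'$ copies of $\Res$ by a polynomial that errs with probability at most $\zeta/(Jm')$ on its own input distribution. Step~3 is linear, so the second item follows.
\end{proof}

\section{Majorities on Low-Degree Sets}

Say that a set $T\subseteq\F_2^s$ has degree at most $E$ if its indicator function does. The next lemma is a dimension argument in the tradition of Smolensky \cite{Smo93}. It is closely related to the correlation bounds for the XOR of majorities in \cite{CHL+26}. We need a bound that holds \emph{relative} to $T$, however small $T$ is, and we give a direct proof.

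\begin{lemma}\label{lem:maj}
Let $T\subseteq\F_2^s$ be a nonempty set of degree at most $E$, where $E\ge1$ is an integer. Let $\ell\ge36E^2$ be odd. Let $Z_1,\dots,Z_b:\F_2^s\to\F_2^\ell$ be affine maps such that $(Z_1,\dots,Z_b)$ is surjective. Then for every $z\in\cube b$,
\[
\Pr_{u\in T}\bigl[\Maj(Z_i(u))=z_i\text{ for all }i\bigr]\ge3^{-b}.
\]
\end{lemma}
\begin{proof}
Invertible affine changes of variables preserve degree. So we may assume that the $Z_i$ are disjoint blocks of variables and that $z$ is the all-ones string.

Identify points with subsets of $[s]$. For a down-closed family $\mathcal D$, let $\mathcal P(\mathcal D)$ be the span of the monomials indexed by $\mathcal D$. The matrix that evaluates these monomials on $\mathcal D$ is unitriangular. So restriction to $\mathcal D$ is a bijection from $\mathcal P(\mathcal D)$ to the functions on $\mathcal D$. The space $\mathcal P(\mathcal D)$ is invariant under translations, so the same holds for every translate $\mathcal D+v$.

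Let $\mathcal D$ be the set of points at which some block has weight below $\ell/2$. Let $\mathcal D'$ be the set of points at which some block has weight below $\ell/2+E$. Both are down-closed. Consider the space $\mathcal V=\mathbf 1_T\cdot\mathcal P(\mathcal D)$.

Every function on $T\cap\mathcal D$ extends to a member of $\mathcal V$, so $\dim\mathcal V\ge|T\cap\mathcal D|$. On the other hand, $\mathcal V\subseteq\mathcal P(\mathcal D')$, and members of $\mathcal V$ vanish outside $T$. So for every $v$, a member of $\mathcal V$ is determined by its values on $T\cap(\mathcal D'+v)$. Averaging over $v$ gives
\[
|T\cap\mathcal D|\le\dim\mathcal V\le|T|\cdot\Pr[U\in\mathcal D'] .
\]
A uniform block has any given weight with probability at most $1/\sqrt\ell$. Therefore
\[
\Pr_{u\in T}[u\notin\mathcal D]\ge\Pr[U\notin\mathcal D']\ge\Bigl(\frac12-\frac{E}{\sqrt\ell}\Bigr)^b\ge3^{-b}.\qedhere
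\]
\end{proof}

\section{The Disperser}

We choose the parameters in the following order. Apart from $\zeta$, each is at most $\poly(\lambda)$.
\begin{itemize}
\item Let $a=20\lambda J$, the output length of $\SExt$.
\item Let $\Samp:\cube a\times[L]\to\mathcal G$ be the extractor of Fact~\ref{fact:guv} for entropy $10\lambda$ and error $1/100$, truncated to $2J$ output bits. We pad its seed so that $L\ge100(a+\lambda)$.
\item Let $b=(J+\lambda)L$, $\zeta=3^{-b}/10$ and $\Delta=\lceil(\lambda+\log(1/\zeta))^{c_2}\rceil$.
\item Let $\Br$ be the function of Lemma~\ref{lem:br} with $t=L$, advice in $[L]$, output length $\lambda+1$ and error $2^{-L}$. Let $w$ be its input length.
\item Let $E=a\Delta+JLw\lambda$, $\ell=36E^2+1$ and $R=(J+\lambda)\ell$.
\item Let $Q$ be the least power of two with $Q\ge2^{50}LR$. Since $\lambda\ge C_0$, we have $\log Q\le\lambda$.
\item Let $R'=w+QR$ and $F_0=1000R'$. Let $\Gamma$ be the least power of two with $\Gamma\ge10^4R'F_0$.
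\end{itemize}
The \emph{levels} are the integers $j\ge1$ with $\Gamma^j\le H$. There are at most $J$ of them, and higher levels are sparser. If there are no levels, the disperser outputs $0^\lambda$. This case will not arise under the hypothesis of Theorem~\ref{thm:disp}.

\begin{algorithm}[ht]
\caption{Disperser ($\Disp$)}\label{alg:disp}
\textbf{Input:} $x\in\cube n$.\qquad\textbf{Output:} a string in $\cube\lambda$.
\begin{enumerate}
\item Let $\sigma=\SExt(x)$.
\item For each level $j$ and each $y\in[L]$:
\begin{enumerate}
\item Compute $\Row^{\Gamma^j,R'}(x,\Samp(\sigma,y))$. Split it into a \emph{prefix} $W_{j,y}$ of $w$ bits and $Q$ \emph{blocks} of $R$ bits.
\item From $\Br(W_{j,y},y)$, read a \emph{challenge} bit $c_{j,y}$ and a \emph{pointer} $\pi_{j,y}\in[Q]$.
\item Split block number $\pi_{j,y}$ into $J+\lambda$ pieces of $\ell$ bits, and take the majority of each piece. The first $J$ majorities are the \emph{responses} $r_{j,y}(1),\dots,r_{j,y}(J)$. The other $\lambda$ form a string $o_{j,y}$.
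\end{enumerate}
\item Level $j$ \emph{passes} if, for every level $j'<j$, we have $r_{j,y}(j')=c_{j',y}$ for at least $0.8L$ values of $y$. In particular, level $1$ always passes.
\item Let $j$ be the highest level that passes. Output the coordinatewise majority of $o_{j,1},\dots,o_{j,L}$, breaking ties in favor of $0$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:disp}
There is a constant $C_1$ such that the following holds. If $P$ is a forest of depth at most $\lambda$ and $\cp(P(U))\le2^{-\lambda^{C_1}}$, then the explicit function $\Disp$ of Algorithm~\ref{alg:disp} maps the image of $P$ onto $\cube\lambda$.
\end{theorem}

\begin{proof}
It suffices to prove the statement for some restriction of $P$. Fix a target $z\in\cube\lambda$.

\paragraph{Choosing the right level.}
Let $\delta'=\min(\delta_0,10^{-4}(R'F_0)^{-2})$ and $\delta=\delta'/(12\Gamma^2)$. Then $1/\delta\le\poly(\lambda)$. For $C_1$ large enough, Theorem~\ref{thm:structure} gives a $\delta$-literal restriction of $P$. It has $n_1\ge1/\delta\ge2F_0\Gamma$ live outputs.

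Let $j^*\ge1$ be the largest integer with $\nu:=F_0\Gamma^{j^*}\le n_1/2$. Then $j^*$ is a level, and $n_1/\nu<2\Gamma$. By Lemma~\ref{lem:tune}, after a further restriction we may assume that
\[
P\text{ is }\delta'\text{-literal}\qquad\text{and}\qquad F_0\le n_P/\Gamma^{j^*}\le2F_0 .
\]
From now on $u$ ranges over the remaining free variables, and $x=P(u)$.

\paragraph{Most sampled hash functions are good.}
Call $g\in\mathcal G$ \emph{good} if its row at level $j^*$ is a surjective affine function of $u$ and its rows at all higher levels are constant. By Lemma~\ref{lem:rows}, the fraction of $g$ that are not good is at most
\[
\frac{R'}{F_0}+2\delta'(2R'F_0)^2+\sum_{i\ge1}\frac{2R'F_0}{\Gamma^i}\le\frac1{100}.
\]
For $\sigma\in\cube a$, let $G_\sigma$ be the set of $y$ for which $\Samp(\sigma,y)$ is good. Call $\sigma$ \emph{good} if $|G_\sigma|\ge0.98L$. By Fact~\ref{fact:guv}, fewer than $2^{10\lambda}$ strings $\sigma$ are not good.

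By Theorem~\ref{thm:sext}, one $20\lambda$-bit block of $\SExt(P(U))$ is $(1/\lambda)$-close to uniform. So $\SExt(P(U))$ is good except with probability $1/\lambda+2^{-10\lambda}$.

The same theorem gives a polynomial map $\tilde\sigma$ of degree at most $\Delta$ that agrees with $\SExt\circ P$ except with probability $\zeta$. Thus $\tilde\sigma(U)$ is good with probability at least $4/5$. Let $\widetilde{\Disp}(u)$ be the output of the algorithm on $P(u)$ when Step~1 uses $\sigma=\tilde\sigma(u)$. We will show that
\begin{equation}\label{eq:goal}
\Pr_u\bigl[\widetilde{\Disp}(u)=z\bigr]\ge3^{-b}/2 .
\end{equation}
Since $3^{-b}/2>\zeta$, this implies that $\Disp(P(u))=z$ for some $u$.

\paragraph{Challenges and pointers at the right level.}
Fix a good string $\sigma$. Run Step~2 with this fixed $\sigma$ and a uniform, unconditioned $u$. For $y\in G_\sigma$ and $j>j^*$, the whole row $(j,y)$ is constant, so $r_{j,y}(j^*)$ is a constant. For $y\in G_\sigma$, each block of the row $(j^*,y)$ is an affine function of $u$. Let $\mathcal V_{y,1},\dots,\mathcal V_{y,Q}$ be the spans of the linear parts of these blocks. They are linearly independent subspaces, each of dimension $R$.

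Let $\mathcal E_\sigma$ be the event that both of the following hold.
\begin{enumerate}
\item[(a)] For every level $j>j^*$, fewer than $0.6L$ indices $y\in G_\sigma$ have $r_{j,y}(j^*)=c_{j^*,y}$.
\item[(b)] There is a set $G'\subseteq G_\sigma$ with $|G'|\ge0.9L$ such that the subspaces $\mathcal V_{y,\pi_{j^*,y}}$, for $y\in G'$, are linearly independent.
\end{enumerate}
This event is determined by the prefixes $W_{j^*,y}$.

\begin{claim}\label{claim:event}
For every good $\sigma$, we have $\Pr_u[\neg\mathcal E_\sigma]\le2^{-a}/10$.
\end{claim}
\begin{proof}
For $y\in G_\sigma$, the prefix $W_{j^*,y}$ is a surjective affine function of $u$. By Lemma~\ref{lem:br}, the pairs $(c_{j^*,y},\pi_{j^*,y})_{y\in G_\sigma}$ are jointly $2^{-L}$-close to uniform. Suppose first that they are exactly uniform.

By Hoeffding's inequality, (a) fails with probability at most $Je^{-L/50}$.

For (b), go through $G_\sigma$ in order. Let $\mathcal V$ be the sum of the subspaces accepted so far, and accept $y$ if $\mathcal V_{y,\pi_{j^*,y}}\cap\mathcal V=\{0\}$. The spaces $\mathcal V_{y,1},\dots,\mathcal V_{y,Q}$ are independent, so at most $\dim\mathcal V\le LR$ of them meet $\mathcal V$ nontrivially. Hence, whatever happened earlier, $y$ is rejected with probability at most $LR/Q\le2^{-50}$. So there are $0.08L$ or more rejections with probability at most $2^L\cdot2^{-4L}$. If there are fewer, the accepted indices satisfy (b).

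In total, $\Pr[\neg\mathcal E_\sigma]\le2^{-L}+Je^{-L/50}+2^{-3L}$. This is at most $2^{-a}/10$ because $L\ge100(a+\lambda)$.
\end{proof}

By a union bound over the at most $2^a$ good strings $\sigma$, with probability at least $4/5-1/10>1/2$ over $u$, the string $\sigma=\tilde\sigma(u)$ is good and $\mathcal E_\sigma$ holds.

\paragraph{Fixing everything of low degree.}
Partition the inputs $u$ according to the value $\sigma$ of $\tilde\sigma(u)$ and the values of all the prefixes $W_{j,y}$ computed with this $\sigma$. Each part $T$ is defined by $a$ equations of degree at most $\Delta$ and at most $JLw$ equations of degree at most $\lambda$. So $T$ has degree at most $E$.

On a part $T$, all challenges and pointers at all levels are constant, and so is the truth value of $\mathcal E_\sigma$. Call $T$ \emph{good} if its $\sigma$ is good and $\mathcal E_\sigma$ holds on it. The good parts cover at least half of the inputs. Fix a good part $T$.

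\paragraph{Sparser levels fail.}
Let $j>j^*$. By (a), at every point of $T$ the equation $r_{j,y}(j^*)=c_{j^*,y}$ holds for fewer than $0.6L+0.02L<0.8L$ values of $y$. So level $j$ does not pass.

\paragraph{The right level can pass.}
Fix a set $G'$ as in (b). On $T$, the blocks selected at level $j^*$ for $y\in G'$ agree with fixed affine functions of $u$, and these functions are jointly surjective. They consist of at most $b$ pieces of $\ell$ bits. The challenges are constants on $T$. By Lemma~\ref{lem:maj}, with probability at least $3^{-b}$ over $u\in T$, every $y\in G'$ satisfies
\[
o_{j^*,y}=z\qquad\text{and}\qquad r_{j^*,y}(j')=c_{j',y}\quad\text{for all }j'<j^* .
\]
Since $|G'|\ge0.9L$, for such $u$ the level $j^*$ passes. It is the highest level that passes, and the output is $z$. Averaging over the parts $T$ proves \eqref{eq:goal}.
\end{proof}

\section{Applications}\label{sec:apps}

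We now derive the theorems of the introduction. Enlarge $C_1$ so that entropy $\lambda^{C_1}$ also suffices for Theorem~\ref{thm:structure} with $d=\lambda$ and $\delta=\delta_0$. Given $k$, set $\lambda=\lfloor k^{1/(4C_1)}\rfloor$. Take the constant $C$ of the introduction to be sufficiently large. Each hypothesis on $k$ then implies that $\lambda\ge\max(C_0,\log n)$. It also implies $\lambda\ge d$ for forests and $\lambda\ge c_0\log S$ for circuits.

\begin{lemma}\label{lem:ac0}
Let $X$ be sampled by a circuit of size $S$ and depth $D$, with $\hinf(X)\ge k\ge(\log S)^{CD}$. Then $X$ is a convex combination of restrictions of the circuit. All but $2/\lambda$ of the weight is on forests of depth at most $\lambda$ whose output has collision probability at most $2^{-\lambda^{C_1}}$.
\end{lemma}
\begin{proof}
Apply a $\theta$-random restriction with $\theta=(c_0\log S)^{-D}$. For $C$ large enough, $\theta k/4\ge\lambda^{C_1}$. By Fact~\ref{fact:switch}, the depth bound fails with probability at most $1/S\le1/\lambda$. By Lemma~\ref{lem:entropy} and Markov's inequality, the collision probability exceeds $2^{-\theta k/4}$ with probability at most $2^{-\theta k/4}\le1/\lambda$.
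\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac0}]
By Lemma~\ref{lem:ac0}, the support of $X$ contains the image of a forest to which Theorem~\ref{thm:disp} applies.
\end{proof}

\begin{lemma}\label{lem:image}
If a forest $P$ of depth $d$ has at least $2^k$ points in its image, then some restriction satisfies $\hinf(P|_\rho(U))\ge\sqrt k/(4d+1)$.
\end{lemma}
\begin{proof}
Let $r$ be the maximum, over inputs $u$, of the number of $j$ with $P(u)\ne P(u+e_j)$. The indicator of each nonempty fiber of $P$ has sensitivity at most $r$. By Fact~\ref{fact:huang}, it is a nonzero real polynomial of degree at most $r^2$, so the fiber has density at least $2^{-r^2}$. Hence $r\ge\sqrt k$.

Fix an input $u$ with $r$ sensitive variables. For each sensitive $j$, choose an output $i(j)$ that differs on $u$ and $u+e_j$. Join $j$ to every other sensitive variable that the tree of $i(j)$ queries on $u$ or on $u+e_j$. The resulting graph has at most $2dr$ edges, so it has an independent set $I$ of size at least $r/(4d+1)$. Fix the variables outside $I$ as in $u$. Then, for each $j\in I$, output $i(j)$ is a literal on variable $j$.
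\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
We have $\sqrt k/(4d+1)\ge k^{1/4}\ge\lambda^{C_1}$. Apply Lemma~\ref{lem:image} and then Theorem~\ref{thm:disp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:somewhere}]
By Theorem~\ref{thm:structure}, preceded by Lemma~\ref{lem:ac0} in the case of circuits, $X$ is $(3/\lambda)$-close to a convex combination of outputs of $\delta_0$-literal forests. By Theorem~\ref{thm:sext}, $\SExt(X)$ is then $(4/\lambda)$-close to a somewhere random source with $J$ blocks of $20\lambda$ bits.

Such a source has length at most $20\lambda^2$ and min-entropy at least $20\lambda$. Define $\Ext$ by applying to $\SExt(X)$ the extractor of Fact~\ref{fact:guv} with error $1/\lambda$. Its seed has $O(\log\lambda)$ bits.
\end{proof}

\section{Open Directions}\label{sec:open}

The main problem left open is a seedless extractor for $\ac$ sources of polylogarithmic entropy. The proof loses uniformity in one place: the right level answers its challenges only with small positive probability. A clean form of the obstacle is as follows. A source consists of $J$ blocks. For some unknown $j$, block $j$ is uniform, the blocks on one side of it are constant, and the blocks on the other side are degree-$d$ polynomials in block $j$. Can one extract explicitly from such a source when the blocks have length $\poly(J,d)$?

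Another route would be to prove that most rows at the denser levels are also very close to uniform. This appears to require analogues of the rank combiners of \cite{CGZ26} whose losses are polynomial in the degree.

Our disperser uses the sampler in only two ways. It needs a restriction that is $\delta$-literal, and it needs the outputs to have low degree. Circuits with parity gates approximately have the second property but need not have the first. We do not know an explicit disperser for $\ac[\oplus]$ sources, even for min-entropy $n-1$.

Finally, we have not tried to optimize the exponents. It would be interesting to handle forests at entropy close to $d+\log n$, and to output $\Omega(k)$ bits.

\end{document}
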